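# Signal Discovery for Impartial Selection and Multi-Unit Auctions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the task of choosing $k$ agents of maximum total value when the information that determines each agent's value is held by her competitors. In impartial selection this information consists of ballots, and no agent should be able to affect her own chance of being chosen. Alon, Fischer, Procaccia and Tennenholtz (2011) gave a randomized mechanism that loses an $O(k^{-1/3})$ fraction of the optimum, and the strongest lower bound we know of is $\Omega(1/k)$. We close this gap: the optimal loss is $\Theta(1/\sqrt{k})$. The lower bound holds for approval ballots, and the upper bound holds for arbitrary weighted ballots. We prove the same tight rate for auctions of $k$ identical goods to bidders whose interdependent values are submodular over signals. Both upper bounds come from one polynomial-time mechanism, which discovers signals in stages and adapts its quotas to what it has learned.

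**Keywords:** Impartial selection · Interdependent values · Signal discovery.

## 1 Introduction

We consider the selection of $k$ winners from a group of agents who evaluate one another. Examples include a funding panel whose applicants also serve as reviewers, and a society that elects a committee from among its members. Each agent submits a ballot, and the goal is to select the agents with the most support. An agent near the cutoff may then gain by withholding support from a close rival. A mechanism is *impartial* if it removes this incentive, meaning that no agent's ballot affects the probability that she is selected [1,15].

Impartiality has a cost, and a basic question is how quickly this cost vanishes as $k$ grows. Alon et al. [1] split the agents at random into $m$ cells and select about $k/m$ agents from each cell, using only the ballots cast outside it. This loses a $1/m$ fraction of the votes. It also loses a fraction of order $\sqrt{m/k}$ because the best agents are not spread evenly over the cells. Balancing the two terms gives a loss of $O(k^{-1/3})$. The same paper proved a lower bound of $\Omega(k^{-2})$, which Bjelde et al. [4] raised to $\Omega(1/k)$. To our knowledge, neither bound has been improved since.

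A similar tension arises in auctions with *interdependent values* [19], where a bidder's signal can raise her rivals' values. For a single good, Gkatzelis et al. [14] address it through *signal discovery*. Their auction gives up on a randomly chosen bidder in order to read her signal, re-evaluates the remaining bidders, and repeats. An invariant shows that the damage caused by these discoveries does not pile up.

In this paper we use a similar staged process with $k$ winners to choose the quota of each cell. This determines the optimal rate for impartial selection, as well as for multi-unit auctions.

### 1.1 Our Results

In Section 3 we present a mechanism that applies to both problems. From the perspective of a single cell, all signals start out hidden, and each stage discovers a random half of the agents who are still hidden. The discovered agents leave with the share of the quota that they currently hold. The rest of the quota is then redistributed among the remaining agents, using the new information.

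Every stage introduces some error into the quota, and there are $\Theta(\log k)$ stages. To keep these errors from accumulating, we reach each cell through two independent discovery histories and average the results. We show that this shrinks the inherited error by a constant factor at every stage. The resulting mechanism loses at most a $35/\sqrt{k}$ fraction of the optimum.

In Section 4 we turn to impartial selection. We first prove that every impartial mechanism loses at least a $(3/20-o(1))/\sqrt{k}$ fraction, even with approval ballots. We then show that our mechanism is a distribution over deterministic impartial mechanisms, and that an impartial variant of it always selects exactly $k$ agents. Hence the optimal approximation ratio is $1+\Theta(1/\sqrt{k})$, with or without weights, and whether or not exactly $k$ agents must be chosen.

Finally, in Section 5 we consider auctions of $k$ identical goods to unit-demand bidders with public valuations that are submodular over signals (SOS). We prove a lower bound of $(1/6-o(1))/\sqrt{k}$ on the loss of any auction that is truthful in expectation. Our mechanism matches it up to a constant factor while being universally truthful.

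These results settle the dependence on $k$, but not the leading constant, which we have not tried to optimize. In particular, they do not improve the known guarantees for small $k$.

### 1.2 Related Work

Impartial selection was introduced by Alon et al. [1] and by Holzman and Moulin [15], following work of de Clippel et al. [8] on impartial division. For one winner and approval ballots, Fischer and Klimm [13] obtained the optimal ratio of 2. Bousquet et al. [5] and Caragiannis et al. [6] gave stronger guarantees when the best agent has many votes.

For several winners, Bjelde et al. [4] improved the guarantees for small $k$ and proved the $\Omega(1/k)$ bound mentioned above. Kurokawa et al. [16] obtain a small loss when each agent reviews far fewer than $k$ others, whereas we place no restriction on the ballots. Cembrano et al. [7] study deterministic mechanisms for weighted ballots.

Our outer structure, a random partition whose cells are ranked using outside ballots, is that of Alon et al. [1]. The idea of letting the other cells determine a cell's quota appears in the Dollar Partition mechanisms of Aziz et al. [3]. Their quotas are proportional to normalized review scores, while ours track the number of top agents in each cell.

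For SOS valuations, Eden et al. [9] gave a 4-approximation for every downward-closed environment, including $k$ identical goods. Amer and Talgam-Cohen [2] obtained a factor of 2 for binary signals under matroid constraints. For a single good, Lu et al. [17] obtained 3.315, and Feldman [12] recently showed that 3 is the tight factor for universally truthful auctions. Constant factors are also known when the valuation functions are private [10,11], a setting that we do not address. None of these guarantees approaches 1 as the supply grows.

From Gkatzelis et al. [14] we take the term *signal discovery*, and their auction also reveals signals in stages by random sampling. They consider one good and valuations that are symmetric within groups of bidders, so the quotas, the averaging step and their analysis have no counterpart there. Our auction lower bound uses the familiar technique of propagating allocations through monotonicity, as in [9,14].

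## 2 Preliminaries

There is a set $N$ of $n$ agents, of whom at most $k\le n$ can win. Each agent $i$ has a private signal $s_i$, and her signal space contains a null signal $0_i$. The value of agent $j$ is a publicly known function $v_j(\mathbf s)\geq 0$ of the signal profile. The welfare of a set of winners is the sum of their values, and $\mathrm{OPT}(\mathbf s)$ is the sum of the $k$ largest values. We write $x_i(\mathbf s)$ for the probability that $i$ wins.

A mechanism has *loss at most* $\varepsilon$ if its expected welfare is at least $(1-\varepsilon)\mathrm{OPT}(\mathbf s)$ at every profile. Equivalently, it achieves a $1/(1-\varepsilon)$-approximation. We consider two classes of instances.

**Ballots.** The signal of $i$ is a vector $(w_{ij})_{j\ne i}$ of nonnegative weights, the null signal is the zero vector, and $v_j(\mathbf s)=\sum_{i\neq j}w_{ij}$. *Approval ballots* have all weights in $\{0,1\}$. A mechanism is *impartial* if $x_i(\mathbf s)$ does not depend on $s_i$, for every $i$. It is *universally impartial* if it is a distribution over deterministic impartial mechanisms.

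**SOS auctions.** Each signal space is finite and totally ordered, with minimum $0_i$. Each $v_j$ is weakly increasing and SOS: for all $i$, all $t\le t'$ and all $\mathbf s_{-i}\le \mathbf s'_{-i}$,
$$v_j(t',\mathbf s_{-i})-v_j(t,\mathbf s_{-i})\ \ge\ v_j(t',\mathbf s'_{-i})-v_j(t,\mathbf s'_{-i}).$$
A bidder's utility is her value if she wins, minus her payment. An auction is *truthful in expectation* if reporting her true signal maximizes each bidder's expected utility whenever the others are truthful. It is *universally IC-IR* if it is a distribution over deterministic auctions that have this property and give truthful bidders nonnegative utility.

For $A\subseteq N$, let $\mathbf s^A$ be the profile that keeps the signals in $A$ and replaces all others by null signals. In both classes, $A\mapsto v_j(\mathbf s^A)$ is a nonnegative monotone submodular set function. For $j\in W\subseteq N$, the *estimate* of $j$ in $W$ is
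$$v_j^W=v_j\big(\mathbf s^{(N\setminus W)\cup\{j\}}\big).$$
This is her value when the signals of the other members of $W$ are hidden. If $j\in C\subseteq W$, then $v_j^W\le v_j^C\le v_j(\mathbf s)$. We also use the following standard fact.

**Lemma 1.** *If a random set $W\ni j$ contains each other agent with probability $p$, then $\mathbb E[v_j^W]\ge(1-p)\,v_j(\mathbf s)$.*

*Proof.* Let $f(A)=v_j(\mathbf s^A)$ and $\delta_i=f(\{1,\dots,i\})-f(\{1,\dots,i-1\})\geq 0$. Submodularity gives $f(A)\ge f(\emptyset)+\sum_{i\in A}\delta_i$, with equality for $A=N$. Each agent belongs to $(N\setminus W)\cup\{j\}$ with probability at least $1-p$, so the claim follows by taking expectations. ∎

## 3 Signal Discovery with $k$ Winners

In this section we describe the mechanism and bound its loss. Everything here applies to both classes of instances.

### 3.1 A Mechanism with Adaptive Quotas

The *ranking* of a set $W$ orders its members by decreasing estimate $v_j^W$, with ties broken by index. To *fill* $W$ with a quota $q\in[0,|W|]$ is to give the agent in position $r$ the share
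$$\min\{1,\max\{0,\,q-r+1\}\}.$$
The shares lie in $[0,1]$ and sum to $q$. For a vector $y$ and a set $A$, we write $y(A)=\sum_{j\in A}y_j$.

The mechanism partitions the agents into cells, some of which may be empty. To find the quotas of the cells, it merges them in random pairs, recursively finds the quotas of the merged cells, and fills each merged cell. A cell then inherits the shares of its own members. This is done twice, independently, and the two results are averaged. Passing from a merged cell to one of its halves is a discovery step, since the signals of the other half become available.

---

**Mechanism 1:** Signal discovery with adaptive quotas

1. Let $m=2^d$ be the largest power of two that is at most $\max\{1,\sqrt k/4\}$.
2. Assign each agent independently and uniformly to one of $m$ cells, obtaining a partition $\Pi$.
3. Let $(q_C)_{C\in\Pi}\leftarrow\mathrm{Quota}(\Pi)$.
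4. In each cell $C$, select the first $\lfloor q_C\rfloor$ agents in the ranking of $C$.

**Procedure** $\mathrm{Quota}(\Pi)$:

5. If $\Pi$ has a single cell, return $k$.
6. For $b=1,2$, independently:
   - Draw a uniformly random perfect matching of the cells of $\Pi$, and merge matched cells to obtain $\Pi^b$.
   - Let $(q^b_W)_{W\in\Pi^b}\leftarrow\mathrm{Quota}(\Pi^b)$.
   - Fill each $W\in\Pi^b$ with the quota $q_W^b$, and let $y^b\in[0,1]^N$ be the resulting shares.
7. Return $q_C=\frac12\big(y^1(C)+y^2(C)\big)$ for each $C\in\Pi$.

---

By induction, every call returns quotas that satisfy
$$0\le q_C\le |C|\qquad\text{and}\qquad \sum_{C}q_C=k. \tag{1}$$
This holds whatever rankings are used for filling. In particular, the mechanism selects at most $k$ agents. It makes $2m-1$ calls, so it uses $O(n\sqrt k)$ value queries and runs in polynomial time. All its random choices can be made before any signal is reported.

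A call is at *level* $\ell$ if its partition has $2^\ell$ cells. In such a call the agents are assigned to the cells independently and uniformly. We will repeatedly use the following consequence.

> **Splitting property.** In a call at level $\ell\ge 1$, fix a branch $b$. Condition on its matching, on $\Pi^b$, and on the random choices made inside $\mathrm{Quota}(\Pi^b)$. This determines $y^b$, while each member of each $W\in\Pi^b$ still lies in either half of $W$ independently with probability $1/2$.

### 3.2 The Welfare Guarantee

Fix a profile $\mathbf s$ with $\mathrm{OPT}=\mathrm{OPT}(\mathbf s)>0$. Write $v_j=v_j(\mathbf s)$, and let $O$ be a set of $k$ agents with the largest values. We count the winners above each threshold $u>0$ separately. Let $L_u=\{j\in O: v_j\ge u\}$, so that $\int_0^\infty|L_u|\,du=\mathrm{OPT}$. For a cell $W$, define
$$P(W)=\{j\in W: v_j^W\ge u\},\qquad G(W)=P(W)\cup(L_u\cap W),\qquad h(W)=|G(W)\setminus P(W)|.$$
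We call the agents in $G(W)\setminus P(W)$ *concealed*. They are the optimal agents whose value reaches $u$ but whose estimate does not.

Let $H_\ell(u)$ be the expected total number of concealed agents in a partition at level $\ell$. An agent $j\in O$ in cell $W$ is concealed exactly when $v_j^W<u\le v_j$. Lemma 1 therefore gives
$$\int_0^\infty H_\ell(u)\,du\le 2^{-\ell}\,\mathrm{OPT}. \tag{2}$$

For each $u$, we compare the mechanism with a *reference run* that uses the same random choices but different rankings. In a cell $W$, the reference ranking lists $P(W)$ first, then the concealed agents, and then everyone else, keeping the actual order within each of the three parts. Primes denote the quotas and shares of this run, which is used only in the analysis.

**Lemma 2.** *In every call, $\sum_{C}\min\{q'_C,|G(C)|\}\ge|L_u|$. Moreover, whenever a cell $W$ is filled in the two runs,*
$$\sum_{j\in W}|y_j-y'_j|\le|q_W-q'_W|+2h(W).$$

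*Proof.* We prove the first claim by induction on the level. At level 0 it holds because $k\ge |L_u|$ and $G(N)\supseteq L_u$.

At a higher level, let $W^b\in\Pi^b$ be the merged cell containing $C$. Estimates can only grow when a cell shrinks, so $G(W^b)\cap C\subseteq G(C)$. Hence both $q'_C$ and $|G(C)|$ are at least
$$\tfrac12\sum_{b=1}^2 y'^{\,b}\big(G(W^b)\cap C\big).$$
The set $G(W)$ is a prefix of the reference ranking of $W$. Summing the last expression over $C$ therefore gives $\frac12\sum_b\sum_{W\in\Pi^b}\min\{q'^{\,b}_W,|G(W)|\}$, which is at least $|L_u|$ by induction.

For the second claim, first change the quota from $q_W$ to $q'_W$ while keeping the actual ranking. This changes the shares by $|q_W-q'_W|$ in total. Since $P(W)$ is a prefix of the actual ranking, the reference ranking is then obtained by moving the $h(W)$ concealed agents forward, one at a time. Each move raises one share by at most 1 and lowers the others by the same total amount. ∎

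The next lemma is the core of the analysis. It shows that the difference between the two runs does not accumulate across levels. Let $\Delta_C=q_C-q'_C$, and for a call at level $\ell$ define
$$a_\ell(u)=\Big(2^\ell\,\mathbb E\sum_C\Delta_C^2\Big)^{1/2}.$$
Note that $a_0(u)=0$. By the Cauchy–Schwarz inequality,
$$\mathbb E\sum_C|\Delta_C|\le a_\ell(u). \tag{3}$$

**Lemma 3.** *For every $\ell\ge1$ and $u>0$,*
$$a_\ell(u)\le\frac{\sqrt3}{2}\,a_{\ell-1}(u)+\sqrt{2^{\ell-1}\big(a_{\ell-1}(u)+2H_{\ell-1}(u)\big)}.$$

*Proof.* We omit the argument $u$. Let $M=2^\ell$. For a random vector $X$ indexed by the $M$ cells, let $|X|$ be its Euclidean length and let $\|X\|^2=M\,\mathbb E|X|^2$. Thus $a_\ell=\|\Delta\|$.

Put $\eta^b=y^b-y'^{\,b}$. For a cell $C$ contained in $W\in\Pi^b$, let $\Delta^b_W=\eta^b(W)$ be the difference between the two quotas of $W$, and define
$$F_C^b=\tfrac12\Delta^b_W,\qquad Z_C^b=\eta^b(C)-\tfrac12\eta^b(W).$$
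Then $\Delta=\frac12(F^1+F^2)+\frac12(Z^1+Z^2)$. The first term is the inherited error and the second is the new error.

*The inherited error.* Each merged cell contributes two coordinates to $F^b$, so $\|F^b\|=a_{\ell-1}$. By (1), the coordinates of $F^b$ sum to zero.

For a matching $\mu$ of the cells, let $T_\mu$ be the orthogonal projection that replaces each matched pair of coordinates by their average. For a fixed vector $\phi$ with zero sum and a uniformly random $\mu$,
$$\mathbb E|T_\mu\phi|^2=\frac12|\phi|^2+\frac12\sum_C\phi_C\,\mathbb E[\phi_{\mu(C)}]=\frac12|\phi|^2-\frac{|\phi|^2}{2(M-1)}\le\frac12|\phi|^2 .$$

Now condition on $\Pi$. The vectors $F^1$ and $F^2$ are then independent and identically distributed, and their mean $\bar F$ has zero sum. If $\mu$ is the matching of the first branch, then $\mu$ is uniform and $T_\mu F^1=F^1$. Hence, with all expectations conditional on $\Pi$,
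$$|\bar F|^2=\mathbb E\langle\bar F,F^1\rangle=\mathbb E\langle T_\mu\bar F,F^1\rangle\le\frac{|\bar F|}{\sqrt2}\,\big(\mathbb E|F^1|^2\big)^{1/2}.$$
It follows that $|\bar F|^2\le\frac12\mathbb E|F^1|^2$, and so
$$\mathbb E\big|\tfrac12(F^1+F^2)\big|^2=\tfrac12\mathbb E|F^1|^2+\tfrac12|\bar F|^2\le\tfrac34\,\mathbb E|F^1|^2.$$
Averaging over $\Pi$ gives $\|\frac12(F^1+F^2)\|\le\frac{\sqrt3}2a_{\ell-1}$.

*The new error.* Condition as in the splitting property, which also determines $y'^{\,b}$. Then $Z^b_C=\frac12\sum_{j\in W}\pm\eta^b_j$ with independent uniform signs. Since $|\eta_j^b|\le1$, Lemma 2 bounds its conditional second moment by
$$\frac14\sum_{j\in W}(\eta_j^b)^2\le\frac14\big(|\Delta_W^b|+2h(W)\big).$$
We sum over both halves of every $W$, take expectations, and apply (3). This gives $\|Z^b\|^2\le\frac M2(a_{\ell-1}+2H_{\ell-1})$. The triangle inequality completes the proof. ∎

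Lemma 3 controls an additive error at each threshold. That is not sufficient for very high thresholds, because a few agents may hold most of the welfare. We handle these agents separately. Let
$$\theta=2\,\mathrm{OPT}/k\qquad\text{and}\qquad B=\{j: v_j>\theta\}.$$
Fewer than $k$ agents can have value above $\theta$, so $B\subseteq O$, and hence $|B|<k/2$. We call a cell $C$ of the final partition *short* if $q_C<|B\cap C|$.

**Lemma 4.** *If $k\ge 35^2$, then for every $j\in B$, the cell containing $j$ is short with probability at most $2/\sqrt k$.*

*Proof.* Let $B'=B\setminus\{j\}$. For a call at level $\ell$, let $C$ be the cell containing $j$, and define
$$g_\ell=\mathbb E[q_C],\qquad Y_\ell=2^\ell\big(q_C-|B'\cap C|\big).$$
We have $g_0=k$ and $Y_0\ge k/2$.

For $\ell\geq1$, consider one branch, with shares $y$ and merged cell $W\supseteq C$. By the splitting property, each agent in $W\setminus\{j\}$ joins $j$ in $C$ independently with probability $1/2$. The conditional expectation of $y(C)$ is therefore $(q_W+y_j)/2$. This gives $g_\ell\le(g_{\ell-1}+1)/2$, and so $g_\ell\le k/2^\ell+1$.

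For $i\in W\setminus\{j\}$, put $\beta_i=y_i-\mathbf 1[i\in B']$, and let $\epsilon_i$ be $1$ if $i\in C$ and $-1$ otherwise. Then
$$2^\ell\big(y(C)-|B'\cap C|\big)=Y_{\ell-1}+2^{\ell-1}y_j+2^{\ell-1}\sum_{i\in W\setminus\{j\}}\epsilon_i\beta_i,$$
where $Y_{\ell-1}$ refers to the recursive call of this branch. The variable $Y_\ell$ is the average of the left-hand side over the two branches.

The function $\varphi(t)=(\max\{0,k/2-t\})^2$ is convex and nonincreasing, and it satisfies $\varphi(t+z)\le\varphi(t)+\varphi'(t)z+z^2$. The signs $\epsilon_i$ are conditionally independent and uniform, so
$$\mathbb E\varphi(Y_\ell)\le\mathbb E\varphi(Y_{\ell-1})+4^{\ell-1}\,\mathbb E\sum_{i\in W\setminus\{j\}}\beta_i^2 .$$
Since $\beta_i^2\le y_i+\mathbf 1[i\in B']$, the last expectation is at most
$$g_{\ell-1}+\frac{|B'|}{2^{\ell-1}}\le\frac{3k}{2\cdot 2^{\ell-1}}+1.$$
Summing over the levels, and using $\varphi(Y_0)=0$, gives $\mathbb E\varphi(Y_d)\le\frac32km+\frac13m^2$.

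The cell of $j$ is short exactly when $Y_d<m$. By Markov's inequality, this has probability at most
$$\frac{\frac32km+\frac13m^2}{(k/2-m)^2}\le\frac{0.38\,k^{3/2}}{0.24\,k^2}\le\frac{2}{\sqrt k},$$
where we used $m\le\sqrt k/4$ and $\sqrt k\ge35$. ∎

**Theorem 1.** *Mechanism 1 has loss at most $35/\sqrt k$, both for ballots and for SOS auctions.*

*Proof.* We may assume that $k\ge35^2$, so that $\sqrt k/8<m\le\sqrt k/4$. Let
$$A_\ell=\Big(\frac1\theta\int_0^\theta a_\ell(u)^2\,du\Big)^{1/2},$$
and note that $\frac1\theta\int_0^\theta a_\ell(u)\,du\le A_\ell$. Lemma 3, Minkowski's inequality and (2) give, for $1\le \ell\le d$,
$$A_\ell\le\frac{\sqrt3}2A_{\ell-1}+\sqrt{2^{\ell-1}A_{\ell-1}+\frac{2\,\mathrm{OPT}}{\theta}}\le\frac{\sqrt3}2A_{\ell-1}+\sqrt{\frac{\sqrt k}{8}A_{\ell-1}+k}.$$
Since $A_0=0$ and $6\sqrt3+\sqrt{5/2}<12$, induction gives $A_d\le12\sqrt k$.

Let $R(u)=\sum_C\min\{\lfloor q_C\rfloor,|P(C)|\}$ be the number of winners whose final estimate is at least $u$. Estimates never exceed values, so the welfare is at least $\int_0^\infty R(u)\,du$.

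First suppose that $u\le\theta$. In every cell,
$$\min\{\lfloor q_C\rfloor,|P(C)|\}\ge\min\{q'_C,|G(C)|\}-|\Delta_C|-h(C)-1.$$
Summing over the cells and applying Lemma 2 and (3), we obtain
$$\mathbb E R(u)\ge|L_u|-a_d(u)-H_d(u)-m .$$

Now suppose that $u>\theta$. Then $L_u\subseteq B$ and $P(C)\subseteq B\cap C$. If $C$ is not short, then $\lfloor q_C\rfloor\ge|B\cap C|$, so every agent in $P(C)$ wins. An agent of $L_u$ is therefore counted in $R(u)$ unless she is concealed or her cell is short. By Lemma 4,
$$\mathbb E R(u)\ge\big(1-2/\sqrt k\big)|L_u|-H_d(u).$$

Integrating the two bounds and using (2), the expected welfare falls below $\mathrm{OPT}$ by at most
$$\theta(A_d+m)+\frac{\mathrm{OPT}}m+\frac{2\,\mathrm{OPT}}{\sqrt k}\le\frac{24.5+8+2}{\sqrt k}\,\mathrm{OPT}\le \frac{35}{\sqrt k}\,\mathrm{OPT}. \qquad∎$$

We end the section with the property from which the incentive guarantees follow.

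**Lemma 5.** *Fix the random choices, an agent $i$, and the signals $\mathbf s_{-i}$. With ballots, neither the quota of $i$'s cell nor her position in its ranking depends on $s_i$. In an SOS auction, raising $s_i$ weakly increases that quota and weakly improves that position.*

*Proof.* Let $W$ be a cell containing $i$, in any call. The estimates of the other members of $W$ do not depend on $s_i$. With ballots, neither does $v_i^W$, so the ranking of $W$ is unchanged. In an auction, raising $s_i$ can only move $i$ forward, leaving the others in the same relative order.

We prove the claim about quotas by induction on the level. At level 0 the quota is always $k$. At a higher level, the quota of the cell $C\ni i$ is the average of $y^1(C)$ and $y^2(C)$. Each $y^b(C)$ is determined by the quota and the ranking of the merged cell containing $i$. With ballots, both are unchanged.

In an auction, the quota of the merged cell weakly increases, which cannot lower any share. Moving $i$ forward by one position leaves $y^b(C)$ unchanged if she passes a member of $C$, and weakly increases it otherwise. ∎

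## 4 Instances with Ballots

We now determine the optimal rate for impartial selection. We give the lower bound first, and then show that Mechanism 1 matches it.

### 4.1 Approximation Lower Bound for Impartial Mechanisms

The construction contains about $\sqrt k/2$ voters who should not be selected. If any one of them withdraws her ballot, she becomes indistinguishable from the agents she had supported, and a constant fraction of those agents must then be selected.

**Theorem 2.** *Let $k\ge4$, $r=\lfloor\sqrt k/2\rfloor$ and $n\ge k+r+2$. Every impartial mechanism that selects at most $k$ of $n$ agents has loss at least $3r/(10k)$, even for approval ballots.*

*Proof.* Consider an impartial mechanism with loss at most $\varepsilon$. Relabeling the agents uniformly at random before running it preserves both impartiality and the guarantee. As is standard [13,15], we may therefore assume that the selection probabilities are invariant under relabeling.

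Let $\sigma=4r-1$, so that $r\sigma\le k$. The profile $\mathbf s$ has $r$ *voters*, $r$ disjoint *blocks* of $\sigma$ agents each, $k-r\sigma$ *extra* agents, and two further agents $z$ and $z'$. The ballots are as follows:

- Voter $i$ approves the agents in block $i$.
- Agent $z$ approves all voters, all block members and all extra agents.
- Agent $z'$ approves the extra agents.

All other ballots are empty. Exactly $k$ agents have value 2, the voters have value 1, and everyone else has value 0.

By symmetry, all voters are selected with the same probability $p$. The expected welfare is at most $2(k-rp)+rp$, while the optimum is $2k$. Hence
$$rp\le2k\varepsilon. \tag{4}$$

Now replace the ballot of voter 1 by the empty ballot. By impartiality, she is still selected with probability $p$. In the new profile, she and the $\sigma$ members of block 1 are approved only by $z$ and approve nobody. By symmetry, each of these $\sigma+1$ agents is selected with probability $p$.

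The only other agents with positive value are $k-\sigma$ agents of value 2 and $r-1$ voters of value 1. The expected welfare is thus at most $2(k-\sigma)+(\sigma+1)p+(r-1)$, while the optimum is $2(k-\sigma)+\sigma\le 2k$. Substituting $\sigma=4r-1$ gives
$$3r-4rp\le2k\varepsilon. \tag{5}$$
Adding four times (4) to (5) yields $3r\le10k\varepsilon$. ∎

### 4.2 An Impartial Mechanism for Weighted Ballots

**Theorem 3.** *For arbitrary weighted ballots, Mechanism 1 is universally impartial, selects at most $k$ agents, and has loss at most $35/\sqrt k$. There is also an impartial mechanism with the same guarantee that always selects exactly $k$ agents.*

*Proof.* Once the random choices are fixed, whether $i$ wins is determined by the quota of her cell and her position in it. By Lemma 5, neither depends on her ballot. Together with Theorem 1, this proves the first statement.

For the second statement, replace line 4 by filling each cell $C$ with $q_C$. The resulting shares $y_i\in[0,1]$ sum to $k$ by (1), and $y_i$ does not depend on $s_i$ by Lemma 5. Every winner of Mechanism 1 has share 1.

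We round the shares by systematic sampling [18]. Place half-open intervals of lengths $y_1,\dots,y_n$ consecutively along $[0,k)$, draw $U$ uniformly from $[0,1)$, and select the agents whose intervals meet $U+\mathbb Z$. This selects exactly $k$ agents, and it selects $i$ with probability $y_i$. The mechanism is therefore impartial, and its welfare is at least that of Mechanism 1. ∎

**Corollary 1.** *In the worst case over $n$, the optimal approximation ratio for randomized impartial selection of $k$ agents is $1+\Theta(1/\sqrt k)$ as $k\to\infty$. This holds for approval and for weighted ballots, and for selecting either at most $k$ or exactly $k$ agents.*

## 5 Instances with SOS Valuations

An auction is less constrained than an impartial mechanism in two respects. A bidder's chance of winning may increase with her signal, and the auctioneer knows in advance whose values each signal affects. We show that the optimal rate is nevertheless the same.

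### 5.1 Approximation Lower Bound for Truthful Auctions

**Theorem 4.** *Let $k\geq 1$ and $r=\lfloor\sqrt k\rfloor$. There is an instance with $k$ goods and valuations that are additive over signals on which every auction that is truthful in expectation has loss at least $r/(6k)$.*

*Proof.* The instance has $r$ *sources*. Source $i$ has a signal $s_i\in\{0,1,\dots,r\}$ and value $1+s_i/(2r^2)$. For each source $i$ and each $t\in\{1,\dots,r\}$, there are $r$ bidders whose value is 2 if $s_i\ge t$ and 0 otherwise. A further $k-r^2$ bidders always have value 2. Bidders other than the sources have only the null signal. Each valuation depends on at most one signal, so it is additive and SOS.

Consider an auction with loss at most $\varepsilon$, and put $\lambda=2k\varepsilon$. Since $\mathrm{OPT}\le 2k$, the expected welfare is within $\lambda$ of the optimum at every profile. Let $X(\mathbf s)$ be the expected number of winning sources, and let $\Omega_c$ be the set of profiles whose source signals sum to $c$.

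At a profile in $\Omega_{r-1}$, exactly $k-r$ bidders have value 2. The optimum serves them and all $r$ sources, so $X(\mathbf s)\ge r-\lambda$.

At a profile in $\Omega_r$, exactly $k$ bidders have value 2, and each source has value at most $1+1/(2r)$. Hence $X(\mathbf s)\le\frac{2r}{2r-1}\lambda$.

A source's value is strictly increasing in her own signal. Adding her incentive constraints for two consecutive signals shows that $x_i(\mathbf s+\mathbf e_i)\ge x_i(\mathbf s)$, where $\mathbf e_i$ is the $i$-th unit vector. For each $i$, the map $\mathbf s\mapsto\mathbf s+\mathbf e_i$ is an injection from $\Omega_{r-1}$ to $\Omega_r$. Therefore
$$|\Omega_{r-1}|\,(r-\lambda)\le\sum_{\mathbf s\in\Omega_{r-1}}X(\mathbf s)\le\sum_{\mathbf s\in\Omega_r}X(\mathbf s)\le|\Omega_r|\,\frac{2r}{2r-1}\,\lambda .$$
Finally,
$$\frac{|\Omega_{r-1}|}{|\Omega_r|}=\binom{2r-2}{r-1}\Big/\binom{2r-1}{r-1}=\frac r{2r-1}.$$
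This gives $r-\lambda\le2\lambda$, and so $\varepsilon\ge r/(6k)$. ∎

### 5.2 A Universally Truthful Auction for $k$ Goods

**Theorem 5.** *For $k$ identical goods and SOS valuations, Mechanism 1 can be implemented as a universally IC-IR auction with loss at most $35/\sqrt k$.*

*Proof.* Fix the random choices and the reports $\mathbf s_{-i}$. By Lemma 5, a report that wins for bidder $i$ continues to win when it is raised. We use the standard critical-signal payments [20]. Losers pay nothing, and a winner $i$ pays $v_i(t_i,\mathbf s_{-i})$, where $t_i$ is her lowest winning report.

This price is the same for all her winning reports. If her true signal is at least $t_i$, then her value is at least the price, and reporting truthfully wins. Otherwise her value is at most the price, and reporting truthfully loses. In both cases truthful reporting is optimal and gives nonnegative utility. The bound on the loss is Theorem 1. ∎

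**Corollary 2.** *The optimal approximation ratio for auctions of $k$ identical goods with SOS valuations is $1+\Theta(1/\sqrt k)$ as $k\to\infty$, both for universally IC-IR auctions and for auctions that are truthful in expectation.*
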